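\documentclass[11pt,letterpaper]{amsart}

\usepackage{amsmath,amssymb,amsfonts,mathtools}
\usepackage[colorlinks=true,linktocpage,citecolor=blue,linkcolor=blue]{hyperref}

\title[Containment in a maximal subgroup is undecidable]{Containment in a maximal subgroup of the Cremona group is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{question}{Question}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\IA}{\mathbb A}
\newcommand{\IC}{\mathbb C}
\newcommand{\IP}{\mathbb P}
\newcommand{\IQ}{\mathbb Q}
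\newcommand{\IZ}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}
\newcommand{\pgl}{\mathfrak{pgl}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\ext}[1]{{\textstyle\bigwedge^{#1}}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\PGL}{PGL}

\begin{document}

\begin{abstract}
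We prove that, for all large $n$, no algorithm decides whether a connected algebraic subgroup of $\Bir(\IP^n)$ lies in a maximal one, even within a single one-parameter family of semisimple subgroups defined over $\IQ$. We deduce this from a universality theorem: the rational points of an arbitrary projective scheme over $\IC(t_1,\dots,t_d)$ classify, up to conjugacy, the maximal connected algebraic subgroups containing a suitable semisimple group.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The classical way to describe the connected algebraic subgroups of the complex Cremona group $\Bir(\IP^n)$ has two parts: one lists the maximal ones, and one shows that they contain all the others. This was done by Enriques for $n=2$ \cite{Enr93} and by Umemura for $n=3$, see \cite{Ume85} and the proof by Blanc, Fanelli and Terpereau \cite{BFT22,BFT23}. In arbitrary dimension, Demazure treated the subgroups of rank $n$ \cite{Dem70}, and Floris and Zikas found infinite families of pairwise non-conjugate maximal subgroups \cite{FlZ25}.

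Blanc asked whether the second part holds in every dimension. After the work of Fong and Zikas on varieties ruled over an irrational curve \cite{Fon20,FZ23}, counterexamples were found by Fanelli, Floris and Zimmermann for $n\geq5$ \cite{FFZ23} and by Koll\'ar for $n=4$ \cite{Kol24}. From dimension four on, a list of maximal subgroups therefore accounts for only some of the connected algebraic subgroups, and one would like to know which.

\begin{question}
Which connected algebraic subgroups of $\Bir(\IP^n)$ lie in a maximal one, and in which maximal ones do they lie?
\end{question}

We show that in large dimension the first half of this question has no effective answer, and that the second half contains the problem of finding the rational points of any projective variety over a rational function field. Both statements hold already for semisimple subgroups. Throughout, \emph{maximal} means maximal among connected algebraic subgroups.

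\begin{maintheorem}\
\begin{enumerate}
\item\label{main:1} Let $V$ be a projective scheme over $K=\IC(t_1,\dots,t_d)$, $d\geq1$. For every sufficiently large $n$ there are a connected semisimple subgroup $G\subset\Bir(\IP^n)$ and explicit maximal subgroups $H_v\supset G$, indexed by the points $v\in V(K)$, such that every maximal subgroup containing $G$ is conjugate to $H_v$ for exactly one $v$.
\item\label{main:2} For every sufficiently large $n$ there is an algebraic family $(G_\lambda)_{\lambda\in\IA^1\setminus\{0,1\}}$ of connected semisimple subgroups of $\Bir(\IP^n)$, defined over $\IQ$, with the following property: no algorithm decides, given $\lambda\in\overline\IQ\setminus\{0,1\}$, whether $G_\lambda$ is contained in a maximal subgroup.
\end{enumerate}
\end{maintheorem}

The family in \eqref{main:2} is given by one fixed rational map, so the dimension, the isomorphism class of the group and a bound on the degrees of its elements are all fixed. Theorem~\ref{thm:family} determines exactly which $G_\lambda$ lie in a maximal subgroup, in terms of a recursively enumerable set of primes that can be prescribed at will. These parameters form a countably infinite set. Thus containment in a maximal subgroup is not a constructible condition either. By \eqref{main:1}, the number of conjugacy classes of maximal subgroups containing a given semisimple group can be any non-negative integer, and can be infinite.

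Here is the idea of the construction. We work on projective bundles over $\IP^2\times F\times\IA^d$, where $F$ is a product of projective spaces. The equations of $V$ are stored in three homogeneous vector bundles $\cM_0,\cM_1,\cM_2$ on $F_K$, in such a way that each point $v$ of the affine cone over $V$ gives a complex $\cM_0\to\cM_1\to\cM_2$. This complex glues the bundles $\Omega^p_{\IP^2}\boxtimes\cM_p$ into a $\PGL_3$-homogeneous bundle $\cE_v$. For the subgroup $\SO_3\subset\PGL_3$ the gluing is invisible over the complement of the invariant conic. Hence all the groups
\[
H_v=\PGL_3\times\Aut(F)\times\PGL_N\quad\text{acting on}\quad\IP(\cE_v\otimes\IC^N)
\]
contain one and the same group $G=\SO_3\times\Aut(F)\times\PGL_N$ of birational maps. If $v\neq0$, then $\cE_v$ is simple and $H_v$ is maximal. Every other connected algebraic group containing $G$, unless it is conjugate to one of these, can be enlarged by means of nilpotent endomorphisms.

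Enlarging a group by vertical unipotent transformations is the mechanism behind the examples in \cite{Fon20,FZ23,FFZ23,Kol24}. There a large unipotent subgroup forces all bigger groups to preserve a fibration; here this is forced by the absence of invariant divisors. The description of homogeneous bundles by quiver representations is due to Bondal and Kapranov \cite{BK90}, see also \cite{OR06}. Encoding endomorphisms by configurations of subspaces is classical \cite{Bre67}, and our encoding of $V$ in an algebra is close to that of Reineke \cite{Rei13}. The passage from \eqref{main:1} to \eqref{main:2} uses a projective form of the undecidability of Hilbert's tenth problem over complex function fields \cite{KR92,Eis04}, which we prove in the appendix.

The dimensions we obtain are very large, and we have not tried to estimate them. Our groups have no dense orbit, and we do not treat the different problem of deciding whether a given subgroup is itself maximal.

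\section{Preliminary results}

Varieties and groups are defined over $\IC$ unless another field is named. A subscript $K$ denotes extension of scalars or, for an object over $\IA^d$, its generic fibre. For a vector bundle $\cF$, we write $\IP(\cF)$ for the bundle of lines in $\cF$.

\begin{remark}\label{rem:lift}
Let $\cF,\cF'$ be vector bundles with isomorphic determinants on a product $B$ of projective spaces. An isomorphism $\IP(\cF)\simeq\IP(\cF')$ over $B$ comes from an isomorphism $\cF\simeq\cF'\otimes\cL$, and the line bundle $\cL$ is trivial because the Picard group of $B$ has no torsion. So it comes from an isomorphism $\cF\simeq\cF'$, unique up to a scalar.
\end{remark}

\subsection{Group actions}
An \emph{algebraic subgroup} of $\Bir(X)$ is an algebraic group acting rationally and faithfully on $X$. We use the basic theory from \cite{Wei55,Dem70} and \cite[Section~2]{BF13}. The image of an algebraic group acting rationally is an algebraic subgroup. Inclusions and conjugations between algebraic subgroups are morphisms of algebraic groups. If $X$ is rational, all algebraic subgroups are linear. The Lie algebra $\fh$ of a connected algebraic subgroup $H$ is a finite-dimensional space of rational vector fields on $X$, and it determines $H$.

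We also use Mostow's theorem \cite{Mos56}: over a field of characteristic zero, a linear algebraic group has a Levi subgroup, and every reductive subgroup is conjugate into it by a rational point of the unipotent radical.

\begin{lemma}\label{lem:fibration}
Let $f\colon X\to Z$ be a smooth projective morphism with connected fibres between smooth quasi-projective varieties. Let $G_1$ be a connected algebraic group of automorphisms of $X$ preserving each fibre, and assume that no $G_1$-invariant prime divisor dominates $Z$. Let $H\supseteq G_1$ be a connected algebraic subgroup of $\Bir(X)$. Then there is a dense open subset $Z_0\subseteq Z$ such that:
\begin{enumerate}
\item\label{fibration:1} the vector fields in $\fh$ are regular on $f^{-1}(Z_0)$;
\item\label{fibration:2} $H$ acts rationally on $Z$, and for $(h,z)$ in an open neighbourhood $\Omega$ of $\{1\}\times Z_0$ in $H\times Z$, the action map $\mu\colon H\times X\dashrightarrow X$ is defined along $\{h\}\times X_z$ and induces an isomorphism $X_z\to X_{hz}$.
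\end{enumerate}
\end{lemma}
\begin{proof}
The space $\fh$ is finite-dimensional and $G_1$-stable, so the union of the polar divisors of its elements is a $G_1$-invariant divisor. Its components are invariant and hence do not dominate $Z$. This gives \eqref{fibration:1}.

Since $f_*\cO_X=\cO_Z$, the fields in $\fh$ descend to $Z_0$. Fix $z\in Z_0$. As $f$ is proper, their flows define a holomorphic map $\Delta_H\times f^{-1}(\Delta)\to X$ sending fibres to fibres, where $\Delta_H\subset H$ and $\Delta\subset Z_0$ are small balls around $1$ and $z$. By uniqueness of flows it agrees with $\mu$ near a general point $(1,x)$, hence wherever $\mu$ is defined. A rational map on a smooth variety is regular at every point where it extends holomorphically, so $\mu$ is regular along $\{1\}\times f^{-1}(Z_0)$. By properness it is regular on the preimage of a Zariski open set $\Omega\supseteq\{1\}\times Z_0$.

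The differential of $f\circ\mu$ along the fibres $\{h\}\times X_z$ vanishes on a Euclidean open set, hence everywhere. So $f\circ\mu$ descends to a morphism $\Omega\to Z$, which is a rational action. Finally, the condition that $X_z\to X_{hz}$ be an isomorphism is open and holds for $h=1$. Shrinking $\Omega$ gives \eqref{fibration:2}.
\end{proof}

The next lemma is an explicit case of Weil's regularisation theorem.

\begin{lemma}\label{lem:cocycle}
Let $H$ be a connected linear algebraic group acting transitively on a variety $O$. Let $K\supseteq\IC$ be a field and $\Gamma$ a linear algebraic $K$-group acting on a smooth projective $K$-variety $Q$. Let $c\colon H_K\times O_K\dashrightarrow\Gamma$ be a rational map with $c(gh,u)=c(g,hu)\,c(h,u)$, and let $H_K$ act rationally on $O_K\times Q$ by $h(u,w)=(hu,c(h,u)w)$.

For general $u\in O(\IC)$, put $\gamma=c(\cdot,u)$. Then there is a homomorphism of $K$-groups $\rho\colon(H_u)_K\to\Gamma$ with $\gamma(hp)=\gamma(h)\rho(p)$, and
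\[
H_K\times^{H_u}Q\dashrightarrow O_K\times Q,\qquad[h,w]\mapsto(hu,\gamma(h)w),
\]
is an equivariant birational map, where the source is the fibre bundle associated with $\rho$.
\end{lemma}
\begin{proof}
The set $O(\IC)$ is dense in $O_K$, so $\gamma$ is a well-defined rational map for general $u$. For general $g,h$, the element $\gamma(gh)\gamma(h)^{-1}=c(g,hu)$ does not change when $h$ is replaced by $hp$ with $p\in H_u$. Hence
\[
\gamma(gh)^{-1}\gamma(ghp)=\gamma(h)^{-1}\gamma(hp).
\]
So $\rho(p)=\gamma(h)^{-1}\gamma(hp)$ is independent of the general element $h$. This formula shows that $\rho$ is regular at each $p$ and multiplicative. The map in the statement is therefore well defined. It is an isomorphism on general fibres over $O$, and it is equivariant by the cocycle identity.
\end{proof}

\subsection{The orthogonal group acting on the plane}
Let $\SO_3\subset\PGL_3$ be the stabiliser of the conic $x_0^2+x_1x_2=0$, and let $U\subset\IP^2$ be the complement of this conic. Then $U$ is affine and is a single $\SO_3$-orbit. The stabiliser of $o=[1:0:0]$ is $\mathrm O_2$. It is its own normaliser in $\SO_3$, it acts irreducibly on $T_oU$, and it preserves the line $x_0=0$.

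\begin{lemma}\label{lem:plane}
A connected algebraic subgroup $H$ of $\Bir(\IP^2)$ containing $\SO_3$ is contained in $\PGL_3$.
\end{lemma}
\begin{proof}
By the theorem of Enriques \cite{Enr93}, there is a birational map $\varphi$ from $\IP^2$ to $\IP^2$ or to a Hirzebruch surface which makes the action of $H$ regular. The second case is impossible, because an invariant ruling would give an $\mathrm O_2$-invariant line in $T_oU$. All faithful actions of $\SO_3$ on $\IP^2$ are linearly conjugate, so we may assume that $\varphi$ commutes with $\SO_3$. Then $\varphi$ is an equivariant automorphism of $U=\SO_3/\mathrm O_2$, hence the identity.
\end{proof}

\begin{lemma}\label{lem:constant}
Let $L\supseteq\IC$ be a field.
\begin{enumerate}
\item\label{constant:1} If $\fg$ is a complex semisimple Lie algebra, then $\fg$ is the only finite-dimensional complex subalgebra of $\fg\otimes L$ containing $\fg$.
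\item\label{constant:2} The only finite-dimensional complex subalgebras of $\pgl_3\otimes L$ containing $\so_3$ are $\so_3$ and $\pgl_3$.
\end{enumerate}
\end{lemma}
\begin{proof}
The simple ideals $\fg_i$ of $\fg$ are pairwise non-isomorphic $\fg$-modules. So a subalgebra as in \eqref{constant:1} is of the form $\bigoplus\fg_i\otimes C_i$, for finite-dimensional subspaces $\IC\subseteq C_i\subseteq L$. Taking brackets shows that $C_i$ is a ring, hence $C_i=\IC$.

For \eqref{constant:2}, write $\pgl_3=\so_3\oplus\mathfrak p$, where $\mathfrak p$ is irreducible of dimension $5$ and $[\mathfrak p,\mathfrak p]=\so_3$. The subalgebra is $(\so_3\otimes C)\oplus(\mathfrak p\otimes C')$. As before $C=\IC$, and then $C'\cdot C'\subseteq\IC$ gives $C'\subseteq\IC$.
\end{proof}

\section{From modules to homogeneous vector bundles}\label{sec:modules}

In this section we realise vector spaces with endomorphisms as homogeneous vector bundles. The point is that the resulting bundles have no morphisms besides the expected ones, equivariant or not.

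Fix integers $s,m\geq1$ and put
\[
F=F_1\times\dots\times F_{s+3}\times\IP^m,\qquad F_i=\IP^{i+2}.
\]
The last factor will only serve to adjust the dimension. Let $\Omega_i$ and $T_i$ be the pull-backs to $F$ of the cotangent and tangent bundles of $F_i$. The Euler sequence
\begin{equation}\label{eq:euler}
0\to\Omega_i\to\cJ_i\to\cO_F\to0
\end{equation}
is $\Aut^\circ(F)$-equivariant, and its class spans $H^1(F,\Omega_i)$.

\begin{construction}\label{cstr:M}
Let $k$ be a field of characteristic zero. By a \emph{module} we mean a finite-dimensional $k$-vector space $R$ with endomorphisms $a_1,\dots,a_s$. Define linear maps $\ell_i\colon R\oplus R\to R$, for $1\leq i\leq s+3$, by
\[
\ell_1(u,w)=u,\quad\ell_2(u,w)=w,\quad\ell_3(u,w)=w-u,\quad\ell_{3+j}(u,w)=w-a_ju.
\]
Tensor the sequences \eqref{eq:euler} with $R$, take their direct sum, and pull it back along $(\ell_i)_i$. This gives an $\Aut^\circ(F)$-linearised vector bundle $\cM(R)$ on $F_k$ and an exact sequence
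\begin{equation}\label{eq:M}
0\to\bigoplus_{i=1}^{s+3}\Omega_i\otimes R\to\cM(R)\to\cO_F\otimes(R\oplus R)\to0.
\end{equation}
The construction is functorial, and the determinant of $\cM(R)$ depends only on $\dim R$. It also works for free modules over a polynomial ring, and commutes with specialisation.
\end{construction}

\begin{proposition}\label{prop:ff}
For any modules $R,R'$, the map $\Hom(R,R')\to\Hom_{\cO_F}(\cM(R),\cM(R'))$ is bijective. In particular, every morphism $\cM(R)\to\cM(R')$ is $\Aut^\circ(F)$-equivariant.
\end{proposition}
\begin{proof}
Apply $\Hom(\Omega_i,\cdot)$ to the sequence \eqref{eq:M} for $R'$. The connecting map is
\[
H^0(T_i)\otimes(R'\oplus R')\to\bigoplus_jH^1(T_i\otimes\Omega_j)\otimes R'.
\]
For $j\neq i$, the K\"unneth formula gives $H^1(T_i\otimes\Omega_j)=H^0(T_i)\otimes H^1(\Omega_j)$, and the $j$-th component of the connecting map is $\mathrm{id}\otimes\ell'_j$. Any two of $\ell'_1,\ell'_2,\ell'_3$ are jointly injective, so the connecting map is injective. Therefore every morphism $f\colon\cM(R)\to\cM(R')$ respects the sequences \eqref{eq:M}.

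We have $\Hom(\Omega_i,\Omega_i)=k$ and $\Hom(\Omega_i,\Omega_j)=0$ for $i\neq j$. So $f$ induces linear maps $f_i\colon R\to R'$ on the subbundle and $f_0\colon R\oplus R\to R'\oplus R'$ on the quotient. They determine $f$, since $H^0(\Omega_i)=0$. Compatibility with the extension classes reads $f_i\ell_i=\ell_i'f_0$ for all $i$. The equations for $i=1,2,3$ give $f_1=f_2=f_3$ and $f_0=f_1\oplus f_1$. The equation for $i=3+j$ then gives $f_{3+j}=f_1$ and $f_1a_j=a'_jf_1$. Thus $f_1$ is a morphism of modules, and it is the only one inducing $f$.
\end{proof}

\section{A family of projective bundles attached to a projective scheme}\label{sec:family}

We now define the groups $G$ and $H_v$ of the Main Theorem. Put $Y=\IA^d$, with $d\geq1$, and $K=\IC(Y)=\IC(t_1,\dots,t_d)$. Let $V$ be a projective $K$-scheme.

\subsection{An algebra}
After a Veronese embedding, $V\subseteq\IP(W)$ is defined by quadratic forms on $W=K^{r+1}$ with coefficients in $\IC[t_1,\dots,t_d]$. Let $b_1,\dots,b_l$ be the associated symmetric bilinear forms, and set
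\[
\beta\colon W\times W\to W':=\ext2W\oplus K^l,\qquad\beta(x',x)=\bigl(x'\wedge x,\,b_1(x',x),\dots,b_l(x',x)\bigr).
\]
For non-zero $x,x'\in W$ we have
\begin{equation}\label{eq:beta}
\beta(x',x)=0\iff[x]=[x']\in V(K).
\end{equation}
Let $\varepsilon,\eta$ be variables with $\varepsilon^2=\eta^2=0$, and consider the triangular $K$-algebra
\[
\Lambda=(\Lambda_{qp})_{0\leq p,q\leq2}=
\begin{pmatrix}
K[\varepsilon]&0&0\\
W\otimes K[\varepsilon]&K&0\\
K[\eta]\otimes W'\otimes K[\varepsilon]&K[\eta]\otimes W&K[\eta]
\end{pmatrix}.
\]
The product $\Lambda_{21}\times\Lambda_{10}\to\Lambda_{20}$ is $(\eta^ix')(x\varepsilon^j)=\eta^i\beta(x',x)\varepsilon^j$, and the other products are the evident ones. In the standard basis of $\Lambda$, the structure constants are polynomials in the $t_i$.

Put $s=\dim_K\Lambda+d$. For $p=0,1,2$, let $R_p$ be the $p$-th row of $\Lambda$. We make it a module in the sense of Construction~\ref{cstr:M}, using the right multiplications by the basis elements of $\Lambda$ and the scalar multiplications by $t_1,\dots,t_d$. Set $\cM_p=\cM(R_p)$. Morphisms between the right ideals $R_p$ are left multiplications, so Proposition~\ref{prop:ff} gives
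\begin{equation}\label{eq:homs}
\Hom(\cM_p,\cM_q)=\Lambda_{qp}
\end{equation}
on $F_K$, and composition is the product of $\Lambda$. Since all the data are polynomial, the $\cM_p$ are defined on $F\times Y$. On each fibre $F\times\{y\}$, the formula \eqref{eq:homs} holds for the specialised algebra.

\subsection{The bundles}
Let $P\subset\SL_3$ be the stabiliser of $o\in\IP^2$. Write $P=P_0\ltimes\exp(\fn)$, where the Levi subgroup $P_0\simeq\GL_2$ also preserves the line $x_0=0$, and $\fn\simeq\IC^2$ is abelian. The homogeneous bundle on $\IP^2$ associated with $\ext p\fn$ is $\Omega^p_{\IP^2}$. Put
\[
\cM=\bigoplus_{p=0}^2\ext p\fn\otimes\cM_p,\qquad
A=\End(\cM_K)=\bigoplus_{p\leq q}\Hom(\ext p\fn,\ext q\fn)\otimes\Lambda_{qp}.
\]
Let $A_+$ be the sum of the terms with $p<q$. The radical of $A$ is $J=K\varepsilon\oplus K\eta\oplus A_+$, and
\begin{equation}\label{eq:levi}
A^\times=(1+J)\rtimes\bigl(\Gm\times\GL(\fn)\times\Gm\bigr)
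\end{equation}
as algebraic groups over $K$. The scalars $t_i$ were included among the endomorphisms of $R_p$ for the following reason.

\begin{lemma}\label{lem:moduli}
If $y,y'\in Y$ and $\cM_y\otimes\IC^N\simeq\cM_{y'}\otimes\IC^N$ on $F$ for some $N\geq1$, then $y=y'$.
\end{lemma}
\begin{proof}
By Proposition~\ref{prop:ff}, the isomorphism comes from an isomorphism of modules. The latter intertwines the scalars $t_i(y)$ and $t_i(y')$ for each $i$.
\end{proof}

Let $e$ be the rank of $\cM$, which does not depend on $m$. From now on $N=e+1$ and $m\geq N$. Put $B=\IP^2\times F$. Its factors have distinct dimensions, so $\Aut(B)=\PGL_3\times\Aut(F)$ is connected. Since $N>s+6$, the simple factors of $\Aut(B)\times\PGL_N$ are pairwise non-isomorphic. Finally, put
\[
Q=\IP(\cM\otimes\IC^N)\to F\times Y,\qquad G_1=\Aut(F)\times\PGL_N,\qquad\Gamma=\GL_N(A)/\Gm.
\]
The group $G_1$ acts on $Q$. By Remark~\ref{rem:lift}, the $K$-group $\Gamma$ is the group of automorphisms of $Q_K$ over $F_K$. By Proposition~\ref{prop:ff}, it commutes with $\Aut(F)$.

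\begin{definition}\label{def:Hv}
Let $v\in\IC[t_1,\dots,t_d]^{r+1}\subset W$ satisfy $\beta(v,v)=0$. We allow $v=0$; the non-zero $v$ represent exactly the points of $V(K)$. Viewing $v$ both in $\Lambda_{10}$ and in $\Lambda_{21}$, we get a complex $\cM_0\to\cM_1\to\cM_2$. Let $P$ act on $\cM$ by the representation $\rho_v$ which is the natural one on $P_0$ and satisfies
\[
\rho_v(\exp\nu)=1+(\nu\wedge\cdot\,)\otimes v,\qquad\nu\in\fn.
\]
This is a representation because $\beta(v,v)=0$. Define a vector bundle and a projective bundle on $B\times Y$ by
\[
\cE_v=\SL_3\times^P\cM,\qquad X_v=\IP(\cE_v\otimes\IC^N)=\SL_3\times^PQ.
\]
The group $\PGL_3\times G_1$ acts faithfully on $X_v$; we denote its image by $H_v$. We put $X=X_0$, and we let $G\subset\Aut(X)$ be the subgroup $\SO_3\times G_1$ of $H_0$.
\end{definition}

The variety $X$ is rational, of dimension $n=d+\dim B+eN-1$. As $m$ varies, $n$ takes all sufficiently large values.

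\begin{remark}\label{rem:orbits}
A fibre of $Q\to F\times Y$ or of $X_v\to B\times Y$ is $\IP(\IC^e\otimes\IC^N)$. The tensors of rank $e$ form one $\PGL_N$-orbit, whose complement has codimension $2$. Hence $G_1$ acts on each fibre of $Q\to Y$, and $H_v$ acts on each fibre of $X_v\to Y$, with an open orbit whose complement has codimension $2$.
\end{remark}

\begin{lemma}\label{lem:sameG}
The bundles $X_v$ and $X$ are $(\SO_3\times G_1)$-equivariantly isomorphic over $U\times F\times Y$.
\end{lemma}
\begin{proof}
Over $U$, the bundle $X_v$ is $\SO_3\times^{\mathrm O_2}Q$. The group $\mathrm O_2$ lies in $P_0$, and $\rho_v|_{P_0}$ does not depend on $v$.
\end{proof}

We use this isomorphism to regard each $H_v$ as a subgroup of $\Bir(X)$ containing $G$.

\begin{lemma}\label{lem:simple}
Work over $K$, or over $\IC$ after specialising at a point of $Y$. If $v,v'$ are non-zero, then $\Hom(\cE_v,\cE_{v'})$ has dimension $1$ when $v$ and $v'$ are proportional, and is zero otherwise.
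\end{lemma}
\begin{proof}
Let $P$ act on $A$ by $f\mapsto\rho_{v'}f\rho_v^{-1}$. Pushing forward to $\IP^2$ gives
\[
\Hom(\cE_v,\cE_{v'})=H^0(\IP^2,\SL_3\times^PA).
\]
The subspace $A_+$ is a $P$-submodule. Its associated bundle is filtered by sums of the bundles $\mathcal Hom(\Omega^p,\Omega^q)$ with $p<q$. These are isomorphic to $\Omega^1$ or $\Omega^2$, so they have no sections. The bundle associated with $A/A_+$ is $\bigoplus_p\mathcal End(\Omega^p)\otimes\Lambda_{pp}$, and all its sections are $\SL_3$-invariant because the $\Omega^p$ are simple. Hence all sections of $\SL_3\times^PA$ are invariant, that is, $\Hom(\cE_v,\cE_{v'})=A^P$.

The $P_0$-invariant elements of $A$ are the triples $(f_0,f_1,f_2)\in\Lambda_{00}\times\Lambda_{11}\times\Lambda_{22}$. Such a triple is $P$-invariant if and only if $f_1v=v'f_0$ and $f_2v=v'f_1$. The coefficients of $\varepsilon$ and $\eta$ in these equations show that $f_0$ and $f_2$ are scalars, and the claim follows.
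\end{proof}

\section{Algebraic groups containing $G$}

We show here that all connected algebraic groups containing $G$ act in the same simple way. Trivialising the bundles $\Omega^p_{\IP^2}$ over an open set, we identify $X$ birationally and $G_1$-equivariantly with $\IP^2\times Q$.

\begin{proposition}\label{prop:structure}
Let $H\supseteq G$ be a connected algebraic subgroup of $\Bir(X)$. Then the following hold:
\begin{enumerate}
\item\label{structure:1} $H=\Aut(F)\times H'$, where $H'$ is the identity component of the centraliser of $\Aut(F)$ in $H$;
\item\label{structure:2} the projection $X\to F\times Y$ is $H'$-invariant;
\item\label{structure:3} there are a homomorphism $\theta\colon H'\to\PGL_3$, with image $\SO_3$ or $\PGL_3$, and a rational map $c\colon H'_K\times\IP^2_K\dashrightarrow\Gamma$ such that $H'$ acts on $\IP^2_K\times Q_K$ by
\[
h(u,w)=\bigl(\theta(h)u,\;c(h,u)w\bigr).
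\]
\end{enumerate}
\end{proposition}
\begin{proof}
Put $Z=\IP^2\times Y$ and $L=\IC(Z)$, and let $\fa$ be the Lie algebra of $\Aut(F)$. By Remark~\ref{rem:orbits}, Lemma~\ref{lem:fibration} applies to $\IP^2\times Q\to Z$ and $G_1$. So $\fh$ lies in the Lie algebra $\mathfrak V$ of vector fields that are regular over the generic point of $Z$. These fields descend to $F\times Z$, which gives an exact sequence of Lie algebras and of $\Aut(F)$-modules
\[
0\to\Mat_N(A\otimes_KL)/L\to\mathfrak V\to(\fa\otimes L)\rtimes\Der_\IC(L).
\]
The group $\Aut(F)$ acts trivially on the left-hand term, by Proposition~\ref{prop:ff}, and on $\Der_\IC(L)$.

Write $\fh=\fh'\oplus\fh''$, where $\fh'$ is the space of $\Aut(F)$-invariants and $\fh''\supseteq\fa$ is the sum of the non-trivial irreducible submodules. Then $\fh'$ maps into $\Der_\IC(L)$, and $\fh''$ maps isomorphically onto the intersection of $\fa\otimes L$ with the image of $\fh$. This intersection is a subalgebra, so it equals $\fa$ by Lemma~\ref{lem:constant}\eqref{constant:1}. Thus $\fh=\fa\oplus\fh'$. Since $\Aut(F)$ has trivial centre, \eqref{structure:1} follows. Moreover $\fh'$ annihilates $\IC(F)$, so the projection to $F$ is $H'$-invariant.

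Let $(h,z)\in H'\times Z$ be general, and let $y,y'\in Y$ be the images of $z$ and $hz$. By Lemma~\ref{lem:fibration}\eqref{fibration:2}, $h$ induces an isomorphism $Q_y\to Q_{y'}$, and we have just seen that it is an isomorphism over $F$. Remark~\ref{rem:lift} and Lemma~\ref{lem:moduli} give $y=y'$. This proves \eqref{structure:2}.

For general $y$, the rational action of $H'$ on $Z$ now restricts to a rational action on $\IP^2\times\{y\}$. Its image contains $\SO_3$, so it lies in $\PGL_3$ by Lemma~\ref{lem:plane}. Hence the image of $\fh'$ in $\Der_\IC(L)$ is contained in $\pgl_3\otimes K$. By Lemma~\ref{lem:constant}\eqref{constant:2} it is $\so_3$ or $\pgl_3$. So $H'$ acts on $Z$ through a homomorphism $\theta$ as in \eqref{structure:3}. Finally, by Lemma~\ref{lem:fibration}\eqref{fibration:2} the automorphisms of $Q_y$ over $F$ found above form an algebraic family over a dense open subset of $H'\times Z$. This family is the rational map $c$.
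\end{proof}

\section{Maximal subgroups containing $G$}

This section is devoted to the following classification, which we prove in three steps.

\begin{theorem}\label{thm:classification}
For $v\neq0$ the group $H_v$ is maximal in $\Bir(X)$. The assignment $[v]\mapsto H_v$ is a bijection from $V(K)$ onto the set of conjugacy classes of maximal subgroups of $\Bir(X)$ that have a member containing $G$.
\end{theorem}

\begin{lemma}\label{lem:maximal}
If $v\neq0$, then $H_v$ is maximal.
\end{lemma}
\begin{proof}
Let $H\supseteq H_v$ be a connected algebraic subgroup, and apply Proposition~\ref{prop:structure}. As $\theta$ is the identity on $\PGL_3\subset H_v$, the Lie algebra $\fh$ is spanned by the Lie algebra of $H_v$ and the Lie algebra $\mathfrak k$ of $\ker\theta$. The fields in $\mathfrak k$ are tangent to the fibres of $X_v\to B\times Y$. By Remark~\ref{rem:orbits} and Lemma~\ref{lem:fibration}\eqref{fibration:1}, applied to $X_v\to Y$ and $H_v$, they are regular over the generic point of $Y$. Lemma~\ref{lem:simple} then gives
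\[
\pgl_N\subseteq\mathfrak k\subseteq\End(\cE_{v,K}\otimes\IC^N)/K=\pgl_N\otimes K.
\]
By Lemma~\ref{lem:constant}\eqref{constant:1} we have $\mathfrak k=\pgl_N$, so $H=H_v$.
\end{proof}

\begin{lemma}\label{lem:distinct}
Let $v,v'$ be non-zero. Then $H_v$ and $H_{v'}$ are conjugate in $\Bir(X)$ if and only if $[v]=[v']$.
\end{lemma}
\begin{proof}
If $v'=av$ with $a\in K^\times$, then the element $(1,a,a^2)\in A^\times$ intertwines $\rho_v$ and $\rho_{v'}$, so the groups are conjugate.

Conversely, let $\psi\colon X_v\dashrightarrow X_{v'}$ be a birational map conjugating $H_v$ onto $H_{v'}$. It conjugates $\PGL_N$ onto $\PGL_N$, because the simple factors are pairwise non-isomorphic. For general $y\in Y$, it maps the open orbit of $X_{v,y}$ isomorphically onto the open orbit of some fibre $X_{v',y'}$. It sends $\PGL_N$-orbits to $\PGL_N$-orbits, so it induces an automorphism of $B$. Composing with an element of $H_{v'}$, we obtain a birational map $X_{v,y}\dashrightarrow X_{v',y'}$ over $B$. By Remark~\ref{rem:orbits} this map is an isomorphism in codimension one. The anticanonical classes are ample over $B$, so it is an isomorphism.

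By Remark~\ref{rem:lift} we get $\cE_{v,y}\otimes\IC^N\simeq\cE_{v',y'}\otimes\IC^N$. Restricting to $\{o\}\times F$ and using Lemma~\ref{lem:moduli}, we find $y'=y$. By Lemma~\ref{lem:simple}, the vectors $v(y)$ and $v'(y)$ are proportional. Since $y$ is general, $[v]=[v']$.
\end{proof}

\begin{proposition}\label{prop:all}
Every maximal subgroup $H$ of $\Bir(X)$ containing $G$ is conjugate to $H_v$ for some $v\neq0$.
\end{proposition}
\begin{proof}
We use the notation of Proposition~\ref{prop:structure}. Let $O$ be the open orbit of $\theta(H')$ in $\IP^2$, so that $O=U$ or $O=\IP^2$. Lemma~\ref{lem:cocycle} gives a point $u\in O$ and a homomorphism $\rho\colon(H'_u)_K\to\Gamma$ such that $X_K$ is $H'$-equivariantly birational to
\[
X'=H'_K\times^{H'_u}Q_K.
\]
This birational map is also $\Aut(F)$-equivariant, since $\Gamma$ commutes with $\Aut(F)$. For $g\in\PGL_N$ we have $c(hg,u)=c(h,u)g$, and therefore $\rho(g)=g$.

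The group $\Gamma$ acts by conjugation on the nilpotent ideal $\Mat_N(J)$ of $\Mat_N(A)$. Let $\cR=H'_K\times^{H'_u}\Mat_N(J)$ be the associated vector bundle on $O_K$.

\begin{claim}\label{cla:nosections}
$H^0(O_K,\cR)=0$.
\end{claim}

We first deduce the proposition from the claim. As $U$ is affine and $J\neq0$, the claim forces $O=\IP^2$, so $\theta$ is surjective. Choose a Levi subgroup of $H'$ containing $\PGL_N$. One of its simple factors maps onto $\PGL_3$, and this factor commutes with the connected group $\PGL_N\subseteq\ker\theta$. We obtain a homomorphism $\SL_3\to H'$ which lifts $\SL_3\to\PGL_3$ and whose image commutes with $\PGL_N$.

The group $\SL_3$ is transitive on $\IP^2$. Restricting $\rho$ to the stabiliser of $u$ in $\SL_3$, and conjugating this stabiliser onto $P$, we get a homomorphism $P_K\to\Gamma$, still denoted by $\rho$, such that
\[
X'=\SL_3\times^PQ_K,\qquad\cR=\SL_3\times^P\Mat_N(J).
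\]
Here $G_1$ acts on $X'$ through its action on $Q_K$. The image of $\rho$ centralises $\PGL_N$. Since $\SL_N$ has no non-trivial characters, the centraliser of $\PGL_N$ in $\Gamma$ is $A^\times/\Gm$. We identify it with the kernel of the projection of $A^\times$ to the first factor $\Gm$ in \eqref{eq:levi}. Thus $\rho$ is a homomorphism $P_K\to A^\times$, and Claim~\ref{cla:nosections} implies that
\begin{equation}\label{eq:nofixed}
\text{no non-zero element of $J$ commutes with $\rho(P)$.}
\end{equation}

We now bring $\rho$ into normal form by conjugating with $K$-points of $A^\times$. By Mostow's theorem we may assume that $\rho(P_0)\subseteq\{1\}\times\GL(\fn)\times\Gm$. The derived group $\SL_2$ of $P_0$ acts trivially on $\ext0\fn$ and $\ext2\fn$. If it also acted trivially on $\ext1\fn$, the equivariant map $d\rho\colon\fn\to A$ would vanish, and $\varepsilon$ would contradict \eqref{eq:nofixed}. So after a further conjugation it acts on $\ext1\fn$ in the natural way. Schur's lemma then gives elements
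\[
x=x_0+x_1\varepsilon\in\Lambda_{10},\qquad x'=x'_0+\eta x'_1\in\Lambda_{21},\qquad x_i,x'_i\in W,
\]
such that, for $\nu\in\fn$, the endomorphism $d\rho(\nu)$ is $(\nu\wedge\cdot\,)\otimes x$ on $\cM_0$, is $(\nu\wedge\cdot\,)\otimes x'$ on $\fn\otimes\cM_1$, and is zero on $\ext2\fn\otimes\cM_2$. Since $\fn$ is abelian,
\[
0=[d\rho(\nu),d\rho(\nu')]=2(\nu\wedge\nu'\wedge\cdot\,)\otimes x'x.
\]
Hence $x'x=0$, that is,
\begin{equation}\label{eq:relations}
\beta(x'_i,x_j)=0\qquad\text{for all }i,j\in\{0,1\}.
\end{equation}
If $x_0=0$, then $\varepsilon$ commutes with $\rho(P)$. If $x'_0=0$, then $\eta$ does. By \eqref{eq:nofixed}, both $x_0$ and $x'_0$ are non-zero. By \eqref{eq:beta} and \eqref{eq:relations}, they define the same point of $V(K)$, and $x_1,x'_1$ are multiples of them. Let $v$ be a polynomial representative of this point. Then $x=vf_0$ and $x'=f_2v$, with units $f_0\in K[\varepsilon]$ and $f_2\in K[\eta]$. After conjugation by $(f_0,1,f_2^{-1})$ we have $x=x'=v$.

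Finally, $\rho(P_0)$ acts trivially on $\ext0\fn$, and $d\rho|_{\fn}$ is $P_0$-equivariant. This forces $P_0$ to act naturally on $\ext1\fn$, and then on $\ext2\fn$. So $\rho=\rho_v$, and $X'$ is $(\SL_3\times G_1)$-equivariantly isomorphic to $X_{v,K}$. Thus $H$ contains a conjugate of $H_v$. By Lemma~\ref{lem:maximal} it equals this conjugate.

It remains to prove Claim~\ref{cla:nosections}. Suppose that $H^0(O_K,\cR)\neq0$. This space is a nilpotent $K$-algebra without unit, on which $H'$ acts by automorphisms. Let $I$ be its last non-zero power. Then $I^2=0$, and $I$ is a rational $H'_K$-module. In other words $I$ is a comodule over $K\otimes\IC[H']$, and hence over $\IC[H']$. So it is a union of finite-dimensional complex representations of $H'$. Since $K\neq\IC$, the space $I$ has infinite dimension over $\IC$, and we can choose such a representation $I_0\subset I$ with $\dim I_0>\dim H$.

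A section $\sigma\in I_0$ defines the automorphism $1+\sigma$ of $X'$ over $O\times F$. As $I^2=0$, this is an action of the vector group $I_0$. It is faithful, because $1+\sigma$ is a scalar only for $\sigma=0$. It commutes with $\Aut(F)$, and $h(1+\sigma)h^{-1}=1+h\cdot\sigma$ for $h\in H'$. Therefore the connected algebraic group $\Aut(F)\times(I_0\rtimes H')$ acts rationally on $X$. Its image contains $H$ and has dimension at least $\dim I_0>\dim H$. This contradicts the maximality of $H$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:classification}]
The groups $H_v$ contain $G$ by Lemma~\ref{lem:sameG}, and they are maximal for $v\neq0$ by Lemma~\ref{lem:maximal}. The assignment is well defined and injective by Lemma~\ref{lem:distinct}, and surjective by Proposition~\ref{prop:all}.
\end{proof}

\section{Proof of Main Theorem}

We apply Theorem~\ref{thm:classification} to a family of projective schemes. For $\lambda\neq0,1$, let $E_\lambda$ be the elliptic curve $y^2=x(x-1)(x-\lambda)$, and put $E=E_3$. The invariant $j(E)=21952/9$ is not an integer, so $\End(E)=\IZ$. For a set $S$ of primes, put
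\[
\Sigma_S=\bigl\{\lambda\in\IC\setminus\{0,1\}\ \big|\ \text{there is an isogeny $E\to E_\lambda$ with degree in $S\cup\{1\}$}\bigr\}.
\]

\begin{theorem}\label{thm:family}
Let $S$ be a non-empty recursively enumerable set of primes. For every sufficiently large $n$, there are a connected semisimple group $G$ and a rational map
\[
\mu\colon\IA^1\times G\times\IP^n\dashrightarrow\IP^n,
\]
both defined over $\IQ$, such that the following hold for every $\lambda\in\IC\setminus\{0,1\}$:
\begin{enumerate}
\item\label{family:1} $\mu(\lambda,\cdot,\cdot)$ is a faithful rational action of $G$ on $\IP^n$;
\item\label{family:2} its image $G_\lambda\subset\Bir(\IP^n)$ is contained in a maximal subgroup if and only if $\lambda\in\Sigma_S$.
\end{enumerate}
\end{theorem}
\begin{proof}
Take $d=3$. Proposition~\ref{prop:H10} provides quadratic forms with coefficients in $\IQ[\lambda,t_1,t_2,t_3]$, defining projective $K$-schemes $V_\lambda$, such that $V_\lambda(K)\neq\varnothing$ if and only if $\lambda\in\Sigma_S$.

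The construction of Section~\ref{sec:family} is polynomial over $\IQ$ in the coefficients of the quadratic forms. The abstract group $G$ and the dimension $n$ depend only on $d,r,l,m$. So the bundles $\cE_0$ attached to the $V_\lambda$ form one vector bundle on $\IA^1\times B\times Y$, defined over $\IQ$. The varieties $X$ form one projective bundle over this base, with a fibrewise action of $G$.

Replace $B$ by the product of the standard affine charts of its factors. Over this affine scheme the vector bundle is an iterated extension of trivial bundles, hence trivial. So the total space of the family of varieties $X$ contains $\IA^1\times\IA^n$ as an open subset, over $\IQ$ and compatibly with the projection to $\IA^1$. In these coordinates the action is a rational map $\mu$, regular along $\IA^1\times\{1\}\times\IA^n$, and it satisfies \eqref{family:1}. By Theorem~\ref{thm:classification}, the group $G_\lambda$ lies in a maximal subgroup if and only if $V_\lambda(K)\neq\varnothing$, which gives \eqref{family:2}.
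\end{proof}

\begin{proof}[Proof of Main Theorem]
Part \eqref{main:1} is Theorem~\ref{thm:classification}, since $X$ is rational and its dimension can be any sufficiently large integer.

For \eqref{main:2}, apply Theorem~\ref{thm:family} to a recursively enumerable set $S$ of primes which is not recursive. Given a prime $p$, one can compute from the modular polynomial of level $p$ a number $\lambda_p\in\overline\IQ\setminus\{0,1\}$ such that there is an isogeny $\varphi\colon E\to E_{\lambda_p}$ of degree $p$. Since $\End(E)=\IZ$, the group $\Hom(E,E_{\lambda_p})$ is infinite cyclic, and it is generated by $\varphi$ because $p$ is square-free. So the degrees of the isogenies $E\to E_{\lambda_p}$ are the numbers $pa^2$, $a\geq1$. Hence $\lambda_p\in\Sigma_S$ if and only if $p\in S$. An algorithm as in \eqref{main:2} would therefore decide membership in $S$, which is impossible.
\end{proof}

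\appendix

\section{Rational points on projective schemes}

Hilbert's tenth problem over $\IC(t_1,t_2)$ and its finite extensions was shown to be undecidable by Kim and Roush \cite{KR92} and by Eisentr\"ager \cite{Eis04}, building on Denef's use of elliptic curves \cite{Den78}. We need a version for projective schemes varying in one algebraic family. As in those papers, integers are encoded by endomorphisms of an elliptic curve, and relations between them by conics. The use of quadratic forms to detect algebraic dependence also appears in \cite{Pop02}. Here $K=\IC(t_1,t_2,t_3)$.

\begin{proposition}\label{prop:H10}
Let $S$ be a non-empty recursively enumerable set of primes. There are finitely many quadratic forms with coefficients in $\IQ[\lambda,t_1,t_2,t_3]$ such that, for each $\lambda\in\IC\setminus\{0,1\}$, the projective $K$-scheme $V_\lambda$ they define has a $K$-point if and only if $\lambda\in\Sigma_S$.
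\end{proposition}

Let $\cA_\lambda=E\times E\times E_\lambda$, with projections $\pi_1,\pi_2,\pi_3$. Putting $t_i=x\circ\pi_i$ makes $L_\lambda=\IC(\cA_\lambda)$ an extension of $K$ of degree $8$. Let $E',E''\in\{E,E_\lambda\}$. A point of $E'(L_\lambda)$ is a morphism $\cA_\lambda\to E'$, that is, a homomorphism plus a constant. For $f\in E'(L_\lambda)$ and $g\in E''(L_\lambda)$, we write $f\parallel g$ if $(f,g)\colon\cA_\lambda\to E'\times E''$ is not surjective. If $g$ is, up to a constant, a surjective homomorphism with connected kernel, then
\begin{equation}\label{eq:parallel}
f\parallel g\iff f-\chi\circ g\text{ is constant for some }\chi\in\Hom(E'',E').
\end{equation}

\begin{lemma}\label{lem:conic}
Let $[a_0:a_1]$ and $[b_0:b_1]$ be the images of $f$ and $g$ in $\IP^1(L_\lambda)$ under the morphisms $[1:y]$. Then $f\parallel g$ if and only if the equation
\begin{equation}\label{eq:conic}
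a_0b_0\,w_0^2=a_1b_0\,w_1^2+a_0b_1\,w_2^2
\end{equation}
has a solution in $\IP^2(L_\lambda)$.
\end{lemma}
\begin{proof}
If $f\parallel g$, the equation is defined over the function field of the image of $(f,g)$, which is a point or a curve. It has a solution by Tsen's theorem.

Otherwise $(f,g)$ is a smooth surjective morphism. Put $a=y\circ f$ and $b=y\circ g$, and let $D$ be a component of the preimage under $f$ of a point of order two. The function $y$ has simple zeros at the points of order two. So $a$ vanishes to order one along $D$. Moreover $g|_D$ is smooth and surjective, so $b|_D$ has a simple zero and is not a square in $\IC(D)$. It follows that $w_0^2-bw_2^2$ is non-zero and of even order along $D$ whenever $(w_0,w_2)\neq(0,0)$. But $aw_1^2$ is zero or of odd order. Hence $w_0^2=aw_1^2+bw_2^2$ has no non-trivial solution.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:H10}]
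By the theorem of Davis, Putnam, Robinson and Matiyasevich \cite{Dav73}, every recursively enumerable set is Diophantine. So there is a finite system of equations in integer unknowns $z_1,\dots,z_q$, each of the form
\[
z_i=1,\qquad z_i+z_j=z_k\qquad\text{or}\qquad z_iz_j=z_k,
\]
such that $S$ is the set of values of $z_1$ on its solutions. We translate this system into relations between unknown points $f_j,g_j,\Psi\in E(L_\lambda)$ and $\Phi\in E_\lambda(L_\lambda)$. The equalities below are understood up to constants, and each equivalence is an instance of \eqref{eq:parallel}.

First, for every $j$ we impose
\[
f_j\parallel\pi_1,\qquad g_j\parallel\pi_2,\qquad f_j+g_j\parallel\pi_1+\pi_2.
\]
This means that $f_j=z_j\pi_1$ and $g_j=z_j\pi_2$ for one integer $z_j$. The three types of equations are then equivalent to
\[
f_i-\pi_1\parallel\pi_2,\qquad f_i+f_j-f_k\parallel\pi_2,\qquad f_i+g_k\parallel\pi_1+g_j,
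\]
respectively, and we impose these as well. Finally we impose
\[
\Phi\parallel\pi_1,\qquad\Psi\parallel\pi_3,\qquad f_1+\Psi\parallel\Phi+\pi_3.
\]
This means that $\Phi=\varphi\pi_1$ and $\Psi=\psi\pi_3$, for homomorphisms $\varphi\colon E\to E_\lambda$ and $\psi\colon E_\lambda\to E$ with $\psi\varphi=z_1$.

Thus the relations can be satisfied if and only if multiplication by some $p\in S$ on $E$ factors through $E_\lambda$. In such a factorisation, either $\deg\varphi=p$ or one of $\varphi,\psi$ is an isomorphism. Conversely, an isogeny of degree $p\in S$ and its dual give a factorisation, and so does an isomorphism, as $S\neq\varnothing$. So the relations can be satisfied if and only if $\lambda\in\Sigma_S$.

It remains to assemble them into a projective family. Put
\[
\delta_i=t_i(t_i-1)(t_i-3)\quad(i=1,2),\qquad\delta_3=t_3(t_3-1)(t_3-\lambda).
\]
Let $T$ be the open subset of $\Spec\IQ[\lambda,t_1,t_2,t_3]$ where $\lambda(\lambda-1)\delta_1\delta_2\delta_3\neq0$, and let $T'\to T$ be the \'etale Galois cover obtained by adjoining the $\sqrt{\delta_i}$. Each $\lambda\in\IC\setminus\{0,1\}$ gives a $K$-point of $T$ whose fibre in $T'$ is $\Spec L_\lambda$. The $\pi_i$ are $T'$-points of the elliptic schemes $E$ and $E_\lambda$. For each of the finitely many relations above, introduce a copy of $\IP^2$ and the equation \eqref{eq:conic}. These equations define a closed subscheme
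\[
V'\subseteq E^{2q+1}\times E_\lambda\times\IP^2\times\dots\times\IP^2
\]
over $T'$. By Lemma~\ref{lem:conic}, $V'(L_\lambda)\neq\varnothing$ if and only if $\lambda\in\Sigma_S$.

Let $V$ be the Weil restriction of $V'$ from $T'$ to $T$ \cite[Section~7.6]{BLR90}. It is obtained by Galois descent from the product of the eight conjugates of $V'$, so it is projective over $T$, and $V_\lambda(K)=V'(L_\lambda)$. Since $T$ is affine and noetherian, a suitable Veronese embedding realises $V$ as a closed subscheme of some $\IP^r_T$ defined by finitely many quadratic forms. Clearing denominators, which are units on $T$, finishes the proof.
\end{proof}

\begin{thebibliography}{BLR90}

\bibitem[BFT22]{BFT22} J.~Blanc, A.~Fanelli, R.~Terpereau, \emph{Automorphisms of $\IP^1$-bundles over rational surfaces}, \'Epijournal G\'eom. Alg\'ebrique \textbf{6} (2022), Art.~23.

\bibitem[BFT23]{BFT23} J.~Blanc, A.~Fanelli, R.~Terpereau, \emph{Connected algebraic groups acting on three-dimensional Mori fibrations}, Int. Math. Res. Not. (2023), 1572--1689.

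\bibitem[BF13]{BF13} J.~Blanc, J.-P.~Furter, \emph{Topologies and structures of the Cremona groups}, Ann. of Math. \textbf{178} (2013), 1173--1198.

\bibitem[BK90]{BK90} A.~I.~Bondal, M.~M.~Kapranov, \emph{Homogeneous bundles}, in: Helices and vector bundles, London Math. Soc. Lecture Note Ser. 148, 1990, 45--55.

\bibitem[BLR90]{BLR90} S.~Bosch, W.~L\"utkebohmert, M.~Raynaud, \emph{N\'eron models}, Springer, 1990.

\bibitem[Bre67]{Bre67} S.~Brenner, \emph{Endomorphism algebras of vector spaces with distinguished sets of subspaces}, J. Algebra \textbf{6} (1967), 100--114.

\bibitem[Dav73]{Dav73} M.~Davis, \emph{Hilbert's tenth problem is unsolvable}, Amer. Math. Monthly \textbf{80} (1973), 233--269.

\bibitem[Dem70]{Dem70} M.~Demazure, \emph{Sous-groupes alg\'ebriques de rang maximum du groupe de Cremona}, Ann. Sci. \'Ecole Norm. Sup. \textbf{3} (1970), 507--588.

\bibitem[Den78]{Den78} J.~Denef, \emph{The Diophantine problem for polynomial rings and fields of rational functions}, Trans. Amer. Math. Soc. \textbf{242} (1978), 391--399.

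\bibitem[Eis04]{Eis04} K.~Eisentr\"ager, \emph{Hilbert's tenth problem for function fields of varieties over $\IC$}, Int. Math. Res. Not. (2004), 3191--3205.

\bibitem[Enr93]{Enr93} F.~Enriques, \emph{Sui gruppi continui di trasformazioni cremoniane nel piano}, Rend. Accad. Lincei (1893), 468--473.

\bibitem[FFZ23]{FFZ23} A.~Fanelli, E.~Floris, S.~Zimmermann, \emph{Maximal subgroups in the Cremona group}, arXiv preprint, 2023.

\bibitem[FlZ25]{FlZ25} E.~Floris, S.~Zikas, \emph{Umemura quadric fibrations and maximal subgroups of $\mathrm{Cr}_n(\IC)$}, Doc. Math. (2025), doi:10.4171/DM/1028.

\bibitem[Fon20]{Fon20} P.~Fong, \emph{Connected algebraic groups acting on algebraic surfaces}, arXiv:2004.05101.

\bibitem[FZ23]{FZ23} P.~Fong, S.~Zikas, \emph{Connected algebraic subgroups of groups of birational transformations not contained in a maximal one}, C. R. Math. \textbf{361} (2023), 313--322.

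\bibitem[KR92]{KR92} K.~H.~Kim, F.~W.~Roush, \emph{Diophantine undecidability of $\IC(t_1,t_2)$}, J. Algebra \textbf{150} (1992), 35--44.

\bibitem[Kol24]{Kol24} J.~Koll\'ar, \emph{Automorphisms of unstable $\IP^1$-bundles}, arXiv:2405.18201.

\bibitem[Mos56]{Mos56} G.~D.~Mostow, \emph{Fully reducible subgroups of algebraic groups}, Amer. J. Math. \textbf{78} (1956), 200--221.

\bibitem[OR06]{OR06} G.~Ottaviani, E.~Rubei, \emph{Quivers and the cohomology of homogeneous vector bundles}, Duke Math. J. \textbf{132} (2006), 459--508.

\bibitem[Pop02]{Pop02} F.~Pop, \emph{Elementary equivalence versus isomorphism}, Invent. Math. \textbf{150} (2002), 385--408.

\bibitem[Rei13]{Rei13} M.~Reineke, \emph{Every projective variety is a quiver Grassmannian}, Algebr. Represent. Theory \textbf{16} (2013), 1313--1314.

\bibitem[Ume85]{Ume85} H.~Umemura, \emph{On the maximal connected algebraic subgroups of the Cremona group II}, in: Algebraic groups and related topics, Adv. Stud. Pure Math. 6, 1985, 349--436.

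\bibitem[Wei55]{Wei55} A.~Weil, \emph{On algebraic groups of transformations}, Amer. J. Math. \textbf{77} (1955), 355--391.

\end{thebibliography}

\end{document}
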